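\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=3cm]{geometry}
\newtheorem{theoA}{Theorem}
\renewcommand{\thetheoA}{\Alph{theoA}}
\newtheorem*{coro*}{Corollary}
\newtheorem{lemm}{Lemma}[subsection]
\newtheorem{prop}[lemm]{Proposition}
\newtheorem{coro}[lemm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Cp}{\mathbf{C}_p}
\newcommand{\Af}{\mathbf{A}_f}
\newcommand{\an}{\mathrm{an}}
\newcommand{\Fl}{\mathrm{Fl}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathscr{B}}
\newcommand{\cM}{\mathscr{M}}
\newcommand{\cK}{\mathscr{K}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\bY}{\overline{Y}}
\newcommand{\bP}{\overline{P}}
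\newcommand{\eps}{\varepsilon}

\title{$p$-adic equidistribution of Hecke orbits on Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider a Shimura variety of arbitrary type and level as a Berkovich space over $\Cp$, together with its Hecke operators at $p$. Suppose that the group is quasi-split at $p$. We construct a canonical finite set of \emph{Shilov points}, and prove that it attracts the Hecke orbit of every point as the operator tends to infinity in a regular direction. The limit measures are indexed by rational flags and connected components. We obtain an exponential rate and the convergence of towers of CM points, and we determine exactly for which groups a finite attractor exists.

No integral model is used. The proof combines a Harnack inequality at infinite level with a new bound for automorphic forms in terms of their values on a single fibre of the Hodge--Tate period map.
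\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and statements of the main results}

On a complex Shimura variety, Hecke orbits of growing degree equidistribute to the invariant volume \cite{COU}. The $p$-adic picture is very different. Herrero, Menares and Rivera-Letelier \cite{HMR1} proved that on the Berkovich $j$-line, Hecke orbits and CM points converge to the Gauss point when the degree or the conductor becomes highly divisible by $p$. Disegni \cite{Dis} studied CM points on Shimura curves with level at $p$. He found several limit points, one for each irreducible component of the special fibre of the canonical model, and asked for a general framework accounting for this finite set of limits.

Both works rest on the deformation theory of one-dimensional formal groups. The aim of this paper is to treat all Shimura varieties, including those of exceptional type, at all primes and levels. We construct the limit points in the generic fibre, by a maximum principle. Their number is finite because they are parametrised by the orbits of a compact open subgroup on a compact homogeneous space.

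\subsection{Shimura varieties and their period maps}
Fix a Shimura datum of dimension $d\geq1$ with group $G$, a prime $p$, and an isomorphism $\mathbf C\cong\Cp$. For a neat level $K\subset G(\Af)$, let $X_K$ be the Shimura variety over $\Cp$. The limit of Berkovich spaces
\[ X:=\varprojlim_K X_K^{\an} \]
is locally compact. We let $G(\Af)$ act on it on the left, so that $X_K^{\an}=K\backslash X$. Let $c\colon X\to\Pi$ be the map to the profinite set of connected components. The action on $\Pi$ is transitive, and factors through an abelian quotient in which the simply connected cover of the derived group has trivial image \cite{De}.

Let $\Fl$ be the flag variety of the datum over $\Cp$, and $L$ its anticanonical bundle, which is very ample. The Hodge--Tate period map
\[ \pi\colon X\to\Fl^{\an} \]
is equivariant for $G(\Af)$, acting on $\Fl$ through $G(\Q_p)$. It pulls $L$ back to the canonical bundle $\omega$ (see \S\ref{inputs}). An \emph{automorphic form} of weight $k\geq 1$ is a section of $\omega^k$ on some $X_K$ with logarithmic poles at infinity. For $z\in\Fl(\Cp)$ and $c\in\Pi$, let $X_{z,c}$ be the part of $\pi^{-1}(z)$ in the component $c$. A basis of $L_z$ turns automorphic forms into functions on $X_{z,c}$.

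\subsubsection*{The group at $p$}
Let $G_1$ be the product of those simple factors of $G^{\rm ad}_{\Q_p}$ that act nontrivially on $\Fl$, and let $G^\flat$ be the kernel of $G(\Q_p)\to G_1(\Q_p)$. Let $\mathbf H$ be the simply connected cover of $G_1$, and put $H=\mathbf H(\Q_p)$ and $\fh=\Lie H$. The group $H$ acts on $X$, preserving each component. Choose a maximal split torus $A$ and a minimal $\Q_p$-parabolic $P_0\supset A$ in $\mathbf H$.

\begin{defi*}
The datum is \emph{proximal at $p$} if $P_0$ fixes a point $\lambda\in\Fl(\Cp)$.
\end{defi*}

This holds if $G$ is quasi-split at $p$, by Borel's fixed point theorem. Assume that it holds. Then $\lambda$ is unique, and
\[ \cB:=G(\Q_p)\lambda=H\lambda \]
is a compact $p$-adic manifold. Let $P\supset P_0$ be the largest $\Q_p$-parabolic fixing $\lambda$, with unipotent radical $N$, and put $\fn=\Lie N$. Let $\bP\supset A$ be the opposite parabolic, and $\Omega\subset\Fl^{\an}$ the open cell, that is, the $\bP$-orbit of $\lambda$.

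Let $A^+$ be the set of $a\in A(\Q_p)$ with $|\alpha(a)|\geq1$ for all positive roots $\alpha$. By the Cartan decomposition, there is a compact set $\Theta\subset G(\Q_p)$ such that each $g\in G(\Q_p)$ can be written as $\theta a\theta'g^\flat$ with $\theta,\theta'\in\Theta$, $a\in A^+$, $g^\flat\in G^\flat$. Fix one such expression for each $g$, and put
\[ b(g):=\theta\lambda,\qquad \rho(g)=\rho(a):=\max_{\alpha\text{ in }\fn}|\alpha(a)|^{-1},\qquad \|g\|=\|a\|:=\max_\alpha|\alpha(a)|. \]
When $\rho(g)$ is small, $g$ contracts most of $\Fl$ towards $b(g)$.

\subsection{Shilov points, basins, and the main result}
\begin{defi*}
A \emph{Shilov point} of $X_{z,c}$ is a point at which every automorphic form attains its maximum modulus on $X_{z,c}$.
\end{defi*}

\begin{theoA}\label{A}
Assume that the datum is proximal at $p$.
\begin{enumerate}
\item For $(b,c)\in\cB\times\Pi$, the fibre $X_{b,c}$ has a unique Shilov point $\zeta(b,c)$. It lies over a generic point of each scheme $X_K$. The map $\zeta\colon\cB\times\Pi\to X$ is continuous and $G(\Af)$-equivariant. For any $K$, its image is the set of points whose $G(\Q_p)$-orbit has finite image in $X_K^{\an}$.
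\item Let $x\in X$, and let $g_n\in G(\Q_p)$ satisfy $\rho(g_n)\to0$ and $b(g_n)\to b$. Assume that
\begin{equation}\tag{$*$}
\rho(g_n)\log\|g_n\|\to0,\qquad\text{or}\qquad G(\Q_p)x\ \text{ is relatively compact.}
\end{equation}
Then for every $K$ and every neighbourhood $U$ of $\Sigma_b:=\zeta(\{b\}\times\Pi)$,
\[ \vol\{\gamma\in K: g_n\gamma x\in U\}\longrightarrow\vol(K). \]
\item Every $N(\Q_p)$-invariant probability measure on a compact $G(\Q_p)$-stable subset of $X$ is supported on $\Sigma_\lambda$.
\end{enumerate}
If the datum is not proximal at $p$, then $X_K^{\an}$ contains infinitely many disjoint non-empty closed sets stable under all Hecke operators at $p$. In particular no finite set attracts all orbits.
\end{theoA}

Condition $(*)$ is automatic for compact Shimura varieties, and for sequences going to infinity along a ray in $A^+$.

The Hecke orbit of $x$ at level $K$ is the probability measure $T_g(x)$ on $X_K^{\an}$ obtained from Haar measure on $K$ by $\gamma\mapsto g\gamma x$. Define $\mu_{b,c}$ in the same way from $\gamma\mapsto\zeta(b,\gamma c)$. It has finite support, and it depends only on the class of $(b,c)$ in the finite set
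\[ (K\backslash\cB)\times\pi_0(X_K). \]
Different classes give disjoint supports. We call these classes \emph{basins}, and say that $T_g(x)$ lies in the basin of $(b(g),g\,c(x))$. Applying part (2) to subsequences gives the following.

\begin{coro*}
Assume proximality, $\rho(g_n)\to0$, and $(*)$. The measures $T_{g_n}(x)$ converge if and only if their basin is eventually constant. If that basin is the class of $(b,c)$, the limit is $\mu_{b,c}$.
\end{coro*}

The last assertion of part (1) identifies the Shilov points in classical cases. On a Siegel variety with hyperspecial level they are the points reducing to generic points of the special fibre, because an isogeny preserves the genericity of an ordinary abelian variety. The equivariance of $\zeta$ says that $\zeta(\lambda,c)$ is fixed by all of $P(\Q_p)$. This is a form of the irreducibility of the ordinary Igusa tower that makes sense without an integral model.

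\subsubsection*{CM points and smaller orbits}
Fix $t\in A^+$, central in $P\cap\bP$, with $\rho(t)<1$.

\begin{theoA}\label{B}
Assume that the datum is proximal at $p$. Let $x\in X$ and $\zeta=\zeta(\lambda,c(x))$.
\begin{enumerate}
\item For almost every $g\in H$, we have $t^ngx\to\zeta$ in $X$.
\item Let $Q\subset H$ be a compact subgroup with $\Lie Q+\Lie\bP=\fh$ and $Q\pi(x)\subset\Omega$. For every non-zero rational function $f$ on the component of $x$ in some $X_K$,
\[ \int_Q\min\Bigl(1,\bigl|\log|f(t^nqx)|-\log|f(\zeta)|\bigr|\Bigr)\,dq=O\bigl(n\rho(t)^n\bigr). \]
In particular the orbits $t^nQx$ equidistribute to the Dirac measure at $\zeta$.
\end{enumerate}
\end{theoA}

If $x$ is a CM point, these are statements about CM points of growing $p$-conductor. For example, let $H=\mathrm{SL}_m(E)$ for a $p$-adic field $E$, with $\Fl=\mathbf P^{m-1}$. Let $x$ be a CM point whose torus $Q\subset H$ comes from a field extension $E'/E$ of degree $m$. Both hypotheses of part (2) hold, since $E'^\times$ is transitive on $E$-rational hyperplanes and its eigenlines lie in none of them. For $m=2$ these are the quasicanonical liftings studied in \cite{Dis}. The condition on $\Lie Q$ is the open orbit condition familiar from towers of special cycles \cite{Lo}.

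\subsection{Idea of proof, a bound on fibres, and organisation of the paper}
The proof rests on the following inequality, which holds for every datum and every prime. Choose sections $\ell_0,\dots,\ell_d$ of $L$ without common zeros, and give $L$, hence $\omega$, the norm for which $\max_i\|\ell_i\|=1$. For $z\in\Fl(\Cp)$ put $\dist(y,z):=\max\|\ell(y)\|$, where $\ell$ runs through a fixed basis of the sections of $L$ vanishing at $z$.

\begin{theoA}\label{C}
Let $z\in\Fl(\Cp)$ and $c\in\Pi$, and fix $K$. There is a constant $C$ such that, for every automorphic form $s$ of level $K$ and weight $k$, and every $x$ in the component $c$,
\[ \|s(x)\|\leq p^{\,Ck\dist(\pi(x),z)}\sup_{X_{z,c}}\|s\|. \]
In particular $X_{z,c}$ is non-empty, and Zariski-dense in its component of $X_K$.
\end{theoA}

To prove it, we show that the supremum of $\|s\|$ along the fibres of $\pi$ obeys a three circles theorem on $\Fl$. This supremum is constant on a copy of $\Z_p^d$ through $z$. The bound then reflects the fact that $\Z_p$ has positive capacity and a Lipschitz Green function.

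Now take $z=\lambda$, and let $u$ be the logarithm of the modulus of an automorphic form over the open cell, normalised to have supremum $0$ on the fibre. By Theorem \ref{C}, $u\circ t^n$ is at most $O(\rho(t)^n)$ over any compact subset of $\Omega$. A Harnack inequality forces it to tend to $0$ at each divisorial point over $\Omega$. Hence the supremum norm on the fibre is multiplicative, and it defines the point $\zeta$. The Harnack inequality has to be uniform in the level. We get this from geometric Sen theory, which shows that divisorial points have large stabilisers.

In \S\ref{sec2} we collect the input from $p$-adic Hodge theory. Theorem \ref{C} is proved in \S\ref{sec3}, and Theorems \ref{A} and \ref{B} in \S\ref{sec4}. The Appendix contains two lemmas used to pass from divisorial points to arbitrary ones.

\subsubsection*{Related work and future directions}
For the $j$-line, sharp rates are found in \cite{HMR2}. Townsend \cite{To} treats isogeny loci on curves in $X(1)^2$. The $p$-adic behaviour of Hecke operators away from $p$ is studied in \cite{GK,Fu}.

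The use of $t$ to contract a Shimura variety towards its ordinary locus comes from Scholze \cite{Sch}, and is central in \cite{BP}. Our \S\ref{divi} depends on Rodr\'iguez Camargo's computation of the Sen operator, which extends work of Pan, and is close in spirit to \cite{He}. Lemma \ref{shilov} is a version of the known relation between Shilov boundaries and Monge--Amp\`ere measures (see \cite{CL,Fa}), and Lemma \ref{izumi} is an inequality of Izumi type. For Hodge type data with good reduction, the irreducibility of Igusa varieties is treated by other methods in \cite{vHX,KS}. For the $\mu$-ordinary locus on smooth integral models, including exceptional ones, see \cite{MY}.

We leave three questions open. We do not treat sequences along which $\rho(g_n)$ stays away from $0$. We do not describe the exceptional set in Theorem \ref{B}(1), which contains those $g$ for which the sequence stays in a proper special subvariety. Finally, we do not prove in general that the Shilov points are divisorial.

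\section{The tower and its periods}\label{sec2}

\subsection{Notation}
Logarithms are to base $p$, and Haar measures on compact groups have volume $1$. The letter $F$ denotes a complete algebraically closed extension of $\Cp$.

Let $K^\flat$ be the product of small compact open subgroups of $G(\Af^p)$ and of $G^\flat$. It commutes with $H$ and acts trivially on $\Fl$ and $L$. As $K^\flat$ and the compact open subgroup $J\subset H$ shrink, the groups $K^\flat J$ form a basis of neighbourhoods of $1$ in $G(\Af)$.

The space $K^\flat\backslash X$ has finitely many connected components. Until \S\ref{concl} we fix one of them, $Y$, which carries an action of $H$. Fix a small $J_0\subset H$. For $J\subset J_0$ open, let $Y_J$ be the corresponding component of $X_{K^\flat J}$. Then $Y=\varprojlim Y_J^{\an}$ is a pro-\'etale $J$-torsor over $Y_J^{\an}$.

Choose a smooth projective toroidal compactification $\bY_{J_0}$ with normal crossings boundary, and let $\bY_J$ be its normalisation in $Y_J$. The space $\bY=\varprojlim\bY_J^{\an}$ is compact, carries an action of $J_0$, and contains $Y$ as a dense open subset. A function or section on an open subset of $\bY$ is \emph{of finite level} if it comes from an analytic one on an open subset of some $\bY_J^{\an}$.

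\subsection{Results from the literature}\label{inputs}
We use the following three facts.

\smallskip
\noindent\textbf{(I)} The log-canonical bundle $\omega$ of $\bY_{J_0}$ is big \cite{Mu}. The spaces
\[ \cM_k:=\varinjlim_JH^0(\bY_J,\omega^k) \]
of logarithmic pluricanonical forms do not depend on the compactification, so they are stable under $H$.

\smallskip
\noindent\textbf{(II)} There are a Hecke-equivariant period map $\pi$ and a Hecke-equivariant isomorphism $\pi^*L\cong\omega\otimes\widehat{\mathscr O}$. Both extend $J_0$-equivariantly to $\bY$, where $\widehat{\mathscr O}$ is the completed structure sheaf of the pro-Kummer-\'etale site. For arbitrary data this follows from \cite[Theorem 1.2]{DLLZ}; see \cite[\S4.4]{BP} and \cite[\S4]{RC2}. The isomorphism is the determinant of the Kodaira--Spencer isomorphism in \cite[Theorem 1.1.4]{RC2}, after a choice of basis of $\Z_p(1)$.

\smallskip
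\noindent\textbf{(III)} A pro-\'etale torsor under a compact $p$-adic Lie group $D$, over a smooth rigid space over $F$, has a geometric Sen morphism. On the torsor, this is a map from the completed tangent bundle to $\Lie D\otimes\widehat{\mathscr O}$. It is functorial in the space and in the group \cite[Theorem 1.0.4]{RC1}. Its construction in toric charts commutes with extension of $F$. For $Y\to Y_J^{\an}$, its image at $x\in Y(F)$ is the nilradical $\fn_{\pi(x)}\subset\fh\otimes F$ of the parabolic subalgebra fixing $\pi(x)$ \cite[Theorem 1.1.4]{RC2}.

\smallskip
We use the same letter for a function or section on $\Fl^{\an}$ and for its pullback to $\bY$.

\begin{lemm}\label{approx}
Let $\ell$ be an analytic section of $L^m$, $m\geq0$, near $\pi(x)$, where $x\in\bY$. Let $e$ be a generator of $\omega^m$ of finite level near $x$, and let $\eps>0$. There is a section $f$ of finite level with $|(\ell-f)/e|<\eps$ near $x$.
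\end{lemm}
\begin{proof}
A toric chart gives a neighbourhood $U$ of $x$ and a log affinoid perfectoid cover $U'\to U$, Galois with profinite group $\Gamma$. The function $\ell/e$ is a $\Gamma$-invariant element of the Banach algebra of $U'$. Its value at a point above $x$ is fixed by the decomposition group. By the Ax--Sen--Tate theorem, it lies in the completion of the union of the residue fields of $x$ at finite levels. So we can choose $f$ satisfying the inequality at $x$. The function $|(\ell-f)/e|$ is continuous and $\Gamma$-invariant on the Berkovich space of $U'$, hence continuous on $U=U'/\Gamma$.
\end{proof}

Recall the norm defined by $\max_i\|\ell_i\|=1$. After shrinking $J_0$, we may assume that $J_0$ preserves it. By the lemma and compactness, we may also assume that $\bY_{J_0}^{\an}$ is covered by open sets carrying sections $f_0,\dots,f_d$ of $\omega$ with
\begin{equation}\label{fi}
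\|\ell_i-f_i\|<1
\end{equation}
on their preimages. Then $\max_i\|f_i\|=1$. The smoothness of $\bY_{J_0}$ will not be used again.

\subsection{Divisorial points}\label{divi}
A Berkovich point of a $d$-dimensional variety over $\Cp$ is \emph{divisorial} if the residue field of its valuation has transcendence degree $d$ over $\overline{\mathbf F}_p$. Such points are dense, lie over the generic point, and have value group $p^{\Q}$. A point of $Y$ is divisorial if its images in the $Y_J^{\an}$ are.

\begin{lemm}\label{generic}
Let $\xi\in Y_J^{\an}$ be divisorial, and let $x\in Y_J(F)$ lie above $\xi$. A small polydisc $B$ around $x$ in $Y_{J,F}^{\an}$ maps entirely to $\xi$.
\end{lemm}
\begin{proof}
Take rational functions $T_1,\dots,T_d$ of modulus $1$ at $\xi$, with algebraically independent residues. Choose $B$ so that $|T_i-T_i(x)|<1$ on it. Then $B$ maps to the fibre of $T$ over the Gauss point of affine space. This fibre is finite, and $B$ is connected.
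\end{proof}

\begin{prop}\label{stab}
Let $\xi\in Y$ be divisorial, with stabiliser $D_\xi\subset J_0$, and let $x\in Y(F)$ lie above $\xi$. Then $\fn_{\pi(x)}\subset\Lie D_\xi\otimes F$.
\end{prop}
\begin{proof}
Take $B$ as in the lemma at level $J_0$. For $J\subset J_0$ open and normal, let $B_J$ be the connected component containing $x$ of the preimage of $B$ at level $J$. It maps to a finite subset of $Y_J^{\an}$, hence to the image of $\xi$. So its stabiliser is contained in $D_\xi J$. Therefore $\varprojlim B_J\to B$ is a reduction of our torsor to a closed subgroup of $D_\xi$. The claim follows from (III).
\end{proof}

\section{Maximum principles}\label{sec3}
In this section we prove Theorem \ref{C}. We do not assume proximality.

\subsection{Shilov boundaries}
Call a metric on a line bundle \emph{piecewise linear} if, for a generator $e$, the function $\log\|e\|$ is locally a $\Q$-linear combination of functions $\log\max_i|f_i|$, with the $f_i$ analytic and without common zeros. The maximum of two such metrics is again piecewise linear.

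\begin{lemm}\label{shilov}
Let $M$ be a big line bundle with a piecewise linear metric, on an integral projective variety $Z$ of dimension $d$ over $\Cp$. There is a finite set $S$ of divisorial points such that:
\begin{enumerate}
\item every section of a positive power of $M$ attains its maximum norm on $S$;
\item if $f_0,\dots,f_r$ are sections of some $M^m$, $m\geq1$, on a neighbourhood of $\xi\in S$, with $\max_i\|f_i\|=1$ identically, then at least $d+1$ of them have norm $1$ at $\xi$.
\end{enumerate}
\end{lemm}
\begin{proof}
Cover $Z^{\an}$ by finitely many strictly affinoid domains, on each of which a power of $M$ has a generator of constant norm $1$. The union of their Shilov boundaries is a finite set of divisorial points satisfying (1), by \cite[Proposition 2.4.4]{Ber}. Let $S$ be a minimal subset satisfying (1), and let $\xi\in S$. By minimality there is a section $\sigma$ of a power of $M^m$ that has norm $1$ at $\xi$ and smaller norm on the rest of $S$.

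For (2), shrink the neighbourhood and discard those $f_i$ whose norm at $\xi$ is less than $1$. We must show that then $r\geq d$. Take a strictly affinoid neighbourhood $V$ of $\xi$ on which $f_0$ is a generator, and put $V_1=\{|f_i/f_0|\leq1\text{ for all }i\}\subset V$. Thus $\|f_0\|=1$ on $V_1$. As $\xi$ is interior to $V$, it lies in the relative interior of the map $(f_i/f_0)_i$ from $V_1$ to the unit $r$-polydisc \cite[Proposition 2.5.8]{Ber}. By \cite[Proposition 2.5.2]{Ber}, the residue at $\xi$ of any power-bounded function on $V_1$ is integral over the $\overline{\mathbf F}_p$-algebra generated by the residues of the $f_i/f_0$.

Let $\phi$ be a rational function with $|\phi(\xi)|=1$. As $M$ is big, $\phi=s/s'$ for sections $s,s'$ of some $M^{mj}$, which we scale to have norm $1$ at $\xi$. After multiplying both by a high power of $\sigma$ and increasing $j$, they have norm at most $1$ on $S$, hence everywhere. Then $s/f_0^j$ and $s'/f_0^j$ are power-bounded on $V_1$. So the residue of $\phi$ is algebraic over the field generated by the $r$ residues above. Since $\xi$ is divisorial, $r\geq d$.
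\end{proof}

\begin{coro}\label{S}
There is a finite union $S\subset Y$ of $J_0$-orbits of divisorial points such that $\|\ell_0\|=1$ on $S$, and every $s\in\cM_k$, of any level, attains its maximum norm on $S$.
\end{coro}
\begin{proof}
Let $S$ be the preimage of the set given by the lemma for $\omega$ on $\bY_{J_0}$. By part (2) and \eqref{fi}, all the $\ell_i$ have norm $1$ on $S$. Let $\sigma_i$ be the elementary symmetric functions of the $J_0$-translates of $s$. They have level $J_0$, and the maximum of $\|s\|$ on an orbit $J_0x$ is $\max_i\|\sigma_i(x)\|^{1/i}$. Now apply part (1) to the $\sigma_i$.
\end{proof}

\subsection{Three circles}
\begin{prop}\label{three}
Let $O\subset\Fl^{\an}$ be open, let $\ell$ be a generator of $L$ on $O$, and let $\tau=\log\max_i|\phi_i|$ for $d$ analytic functions $\phi_1,\dots,\phi_d$ on $O$. For $s\in\cM_k$ put
\[ M(y):=\sup\{\log|s/\ell^k|(x): x\in\bY,\ \pi(x)\in O,\ \tau(x)\leq y\}, \]
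with $\sup\emptyset=-\infty$. Let $y_1<y_2$ be rational numbers such that $\{\tau\leq y_2\}\subset O$ is compact. Then for $0<\delta<1$ and $y=(1-\delta)y_1+\delta y_2$,
\[ M(y)\leq(1-\delta)M(y_1)+\delta M(y_2). \]
\end{prop}
\begin{proof}
Suppose not. Since $M$ is non-decreasing, there is a rational $\alpha>0$ with $M(y)-\alpha y>M(y_i)-\alpha y_i$ for $i=1,2$. (If $M(y_1)=-\infty$, any large $\alpha$ will do.) On the compact set $E=\{y_1\leq\tau\leq y_2\}\subset\bY$, the function $\log|s/\ell^k|-\alpha\tau$ then has a finite maximum $m_0$, which is not attained where $\tau=y_i$. The compact set $E'$ where it is attained lies in $\{y_1'<\tau<y_2'\}$ for some rational $y_1<y_1'<y_2'<y_2$.

Choose an integer $B$ with $p^{-B}\sup\|s\|<p^{m_0}$. Choose a continuous rational piecewise affine function $\vartheta$ on $[y_1,y_2]$ with $\vartheta(w)\geq\alpha w$, with equality on $[y_1',y_2']$. Define a metric on $\omega^k$ by
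\[ \|e\|':=\max\bigl(|e/\ell^k|\,p^{-\vartheta(\tau)},\ p^{-B}\|e\|\bigr)\ \text{ on }E,\qquad \|e\|':=p^{-B}\|e\|\ \text{ elsewhere}. \]
We take $\vartheta(y_1)$ and $\vartheta(y_2)$ so large that the second term dominates near $\{\tau=y_1\}\cup\{\tau=y_2\}$. By Lemma \ref{approx} and compactness, this metric comes from a piecewise linear metric at some finite level. The function $\|s\|'$ attains its maximum exactly on $E'$.

Choose $m\geq1$ with $m\alpha\in\Z$. Near $E'$ we have $\max_i\|\ell^{km}\phi_i^{m\alpha}\|'=1$. By Lemma \ref{approx}, the same identity holds locally for $d$ sections of finite level. As $E'$ is compact, one level $J$ serves for all these sections and for the metric. Apply Lemma \ref{shilov} on $\bY_J$. By part (1), the image of $E'$ meets the finite set it provides, and this contradicts part (2).
\end{proof}

\subsection{Comparison of two divisorial points}
Call a function on an open subset of $\bY$ \emph{psh} if it is locally obtained from real constants and functions $\log|f|$, with $f$ of finite level, by finitely many maxima and positive linear combinations. A real-valued function $v$ on $\bY$ is \emph{$\eps$-psh} if $v-\eps\log\|e\|$ is psh for all local generators $e$ of $\omega$ of finite level. Constants are $\eps$-psh by \eqref{fi}. By compactness, an $\eps$-psh function is invariant under an open subgroup of $J_0$. So its average over any $J\subset J_0$ is again $\eps$-psh.

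\begin{lemm}\label{izumi}
Let $J\subset J_0$ be open, and let $\xi,\xi'\in Y$ be divisorial. There is a constant $\kappa$ such that $|v(\xi)-v(\xi')|\leq\kappa\eps$ for all $\eps>0$ and all $J$-invariant $\eps$-psh functions $v$.
\end{lemm}
\begin{proof}
Choose points of $Y_J(F)$ above $\xi$ and $\xi'$, and let $Z$ be the normalisation of an irreducible projective curve through them in $\bY_{J,F}$. By Lemma \ref{generic}, there are type-$2$ points $y,y'\in Z^{\an}$ mapping to the images of $\xi,\xi'$.

We use potential theory on Berkovich curves \cite{Th}. There is a finite cover of $Z$ mapping to a level at which the local expressions for $v$ are defined. On this cover, $v$ is piecewise affine on a finite graph and locally constant outside it, and $\Delta v+\eps c_1(\omega)\geq0$. Pushing forward, the same holds on $Z$. The curvature $c_1(\omega)$ is a positive measure of mass $\deg(\omega|_Z)$. So the negative part of $\Delta v$ has mass at most $\eps\deg(\omega|_Z)$. Integrating $\Delta v$ over the sets $\{v>w\}$ shows that this number bounds all slopes of $v$. We may take for $\kappa$ the product of $\deg(\omega|_Z)$ and the length of a path from $y$ to $y'$.
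\end{proof}

Apply this to the $1$-psh functions $\max(k^{-1}\log\|s\|,-B)$ for large $B$, and use Corollary \ref{S}. For each $J$ and each divisorial $\xi$, we get a constant $C$ such that
\begin{equation}\label{iz}
\sup\nolimits_{\bY}\|s\|\leq p^{Ck}\|s(\xi)\|\qquad\text{for all $k$ and all $s\in\cM_k$ of level $J$.}
\end{equation}

\subsection{Proof of Theorem \ref{C}}
It suffices to prove the inequality on $Y$, for non-zero forms of a fixed level $J\subset J_0$.

\emph{The fibre of $\bY$ over $z$ is non-empty.} Choose an open Bruhat cell $O\cong\mathbf A^d$ with origin $z$. It is the non-vanishing locus of a section $\ell$ of $L$. If the fibre is empty then, by compactness, so is the preimage of a small polydisc around $z$. Proposition \ref{three}, applied to the coordinates, shows that every form vanishes on $\pi^{-1}(O)$. This open set is therefore empty, and $\ell$ vanishes on $\bY$. This contradicts Corollary \ref{S} for a norm with $\ell_0=\ell$.

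\emph{Coordinates.} Choose $V_1,\dots,V_d\in\fh$ whose images form a basis of the tangent space at $z$. After multiplying them by a power of $p$, the map
\[ (T_i)\mapsto\exp\Bigl(\sum T_iV_i\Bigr)z \]
identifies the open unit polydisc with a neighbourhood $O$ of $z$ on which $L$ has a generator $\ell$ of norm $1$. We may also assume that $\exp(\sum T_iV_i)\in J$ for $T_i\in\Z_p$. For $0\leq r<1$, let $m(r)$ be the supremum of $\log\|s\|$ over the preimage in $\bY$ of the closed polydisc of radius $r$. As $\|s\|$ is $J$-invariant, $m(0)$ is also its logarithmic supremum over the preimage of $(p\Z_p)^d$.

\emph{The Green function of $p\Z_p$.} For $j\geq1$, let $q_j(T)=\prod_{i=0}^{p^j-1}(T-pi)$. Its modulus is a strictly increasing function of the distance from $T$ to the set of roots. If this distance is $p^{-1-n}$, with $0\leq n\leq j$, then
\[ \log|q_j(T)|=y_n:=-(p^j+p^{j-1}+\dots+p^{j-n}). \]
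Take $\phi_i=q_j(T_i)$ in Proposition \ref{three}. Then $\{\tau\leq y_n\}$ is the closed $p^{-1-n}$-neighbourhood of $(p\Z_p)^d$, and
\[ y_n=(1-\delta)y_j+\delta y_0,\qquad \delta=\frac{p^{-n}-p^{-j}}{1-p^{-j}}. \]
We have $M(y_0)=m(p^{-1})$. By compactness, $M(y_j)$ decreases to $m(0)$ as $j\to\infty$. Therefore
\begin{equation}\label{mahler}
m(p^{-1-n})\leq(1-p^{-n})\,m(0)+p^{-n}\,m(p^{-1})\qquad(n\geq1).
\end{equation}

The preimage of the polydisc of radius $p^{-2}$ has non-empty interior, so it contains a divisorial point. By \eqref{iz}, $m(p^{-2})\geq\log\sup\|s\|-Ck$. The case $n=1$ of \eqref{mahler} now gives $m(0)\geq\log\sup\|s\|-2Ck$, and the general case gives
\[ m(p^{-1-n})\leq m(0)+2Ck\,p^{-n}\qquad(n\geq0). \]
On the polydisc of radius $p^{-1}$, the function $\dist(\cdot,z)$ is comparable to $\max|T_i|$. Outside it, it is bounded below by a positive constant. This proves the inequality of Theorem \ref{C}, with the supremum taken over the fibre in $\bY$.

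\emph{Removing the boundary.} As $\omega$ is big, there is a non-zero form $s_0$ of level $J$ that vanishes on the boundary. Apply the inequality to $s^ns_0$, take $n$-th roots, and let $n\to\infty$. This gives the inequality for the fibre in $Y$, at all $x$ with $s_0(x)\neq0$. These points are dense, so it holds everywhere. \qed

\section{Dynamics}\label{sec4}
We assume proximality until the last paragraph of this section.

\subsection{The open cell}
The dual of $H^0(\Fl,L)$ is an irreducible representation of $\mathbf H$ over $\Cp$, and $\lambda$ is its highest weight line. From now on $\ell_0$ is the section that is non-zero on this line and kills the other weight spaces. Thus $\Omega=\{\ell_0\neq0\}$, and $\bP$ acts on $\ell_0$ through a character. We choose $\ell_1,\dots,\ell_d$ to vanish at $\lambda$, and put
\[ h:=-\log\|\ell_0\|=\log\max(1,|\ell_1/\ell_0|,\dots,|\ell_d/\ell_0|),\qquad\Omega_R:=\{h\leq R\}. \]
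The compact sets $\Omega_R$ exhaust $\Omega$. The function $h$ vanishes at $\lambda$ and on $S$, and is invariant under $\bP(\Q_p)\cap J_0$.

Any other weight is obtained from the highest one by subtracting positive roots, at least one of which occurs in $\fn_\lambda\subset\fn\otimes\Cp$. Hence for each section $\ell$ vanishing at $\lambda$, and each $R$, there is a constant $C$ with
\begin{equation}\label{contract}
|\ell/\ell_0|(ay)\leq C\rho(a)\qquad(y\in\Omega_R,\ a\in A^+).
\end{equation}

\begin{lemm}\label{open}
Let $\xi\in Y$ be divisorial, with $\pi(\xi)\in\Omega$. Let $\bP_1\subset\bP(\Q_p)$ be a compact open subgroup. There is an open subgroup $J\subset J_0$ with $J\xi\subset\bP_1\xi$.
\end{lemm}
\begin{proof}
It suffices to show that $\mathfrak e:=\Lie\bP+\Lie D_\xi$ equals $\fh$, for then $\bP_1D_\xi$ is a neighbourhood of $1$. Let $\mathfrak e_\infty$ be a limit point of $\mathrm{Ad}(t^n)\mathfrak e$ in the Grassmannian of $\Q_p$-subspaces of $\fh$. It contains $\Lie\bP$. With $x$ as in Proposition \ref{stab}, $\mathrm{Ad}(t^n)\mathfrak e\otimes F$ contains $\fn_{t^n\pi(x)}$, and $t^n\pi(x)\to\lambda$ by \eqref{contract}. So $\mathfrak e_\infty\otimes F$ contains $\fn_\lambda$, and with it all Galois conjugates of $\fn_\lambda$.

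The group $P$ is the intersection of the Galois conjugates of the stabiliser of $\lambda$. Taking orthogonals for the Killing form, we see that the conjugates of $\fn_\lambda$ span $\fn\otimes F$. Thus $\mathfrak e_\infty=\fh$, and $\mathfrak e$ has the same dimension.
\end{proof}

\subsection{A Harnack inequality}
Let $\bP_1$ be an open subgroup of $\bP(\Q_p)\cap J_0$. Let $\mathscr W(\bP_1)$ be the set of $\bP_1$-invariant functions on $\pi^{-1}(\Omega)\subset\bY$ of the form
\[ w=k^{-1}\log|s/\ell_0^k|+\text{constant},\qquad 0\neq s\in\cM_k. \]
The weight and the level of $s$ are arbitrary. These functions are psh by Lemma \ref{approx}.

\begin{prop}\label{harnack}
Let $\xi,\xi'\in Y$ be divisorial points over $\Omega$. There is an $R$ such that every $w\in\mathscr W(\bP_1)$ with $w\leq0$ on $\pi^{-1}(\Omega_R)$ satisfies $w(\xi')\geq2w(\xi)$.
\end{prop}
\begin{proof}
Choose $J$ as in Lemma \ref{open} for both points, and then $\kappa$ as in Lemma \ref{izumi}. Put $R=2+2(h(\xi)+\kappa)$. Given $w$, let $B>-2w(\xi)\geq0$ and $\eps=B/(R-1)$. Define a function on $\bY$ by
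\[ v:=\max(w-\eps h,-B)\ \text{ on }\{h<R\},\qquad v:=-B\ \text{ on }\{R-1<h\leq\infty\}. \]
The definitions agree on the overlap, since $w\leq0$ there. For a local generator $e$ of $\omega$, the function $w-\eps h-\eps\log\|e\|=w+\eps\log|\ell_0/e|$ is psh over $\Omega$. So $v$ is $\eps$-psh.

The function $v$ is $\bP_1$-invariant, hence constant on $J\xi$ and on $J\xi'$. Applying Lemma \ref{izumi} to its $J$-average, we find
\[ v(\xi')\geq w(\xi)-\eps h(\xi)-\eps\kappa\geq w(\xi)-B/2>-B. \]
Therefore $w(\xi')\geq v(\xi')\geq w(\xi)-B/2$. Now let $B$ decrease to $-2w(\xi)$.
\end{proof}

\subsection{Construction of the Shilov point}
Let $Y_\lambda$ be the fibre of $Y$ over $\lambda$. For $s\in\cM_k$ put $|s|_\lambda:=\sup_{Y_\lambda}|s/\ell_0^k|$. If $s\neq0$, this is positive by Theorem \ref{C}, and we define
\[ u=u_s:=k^{-1}\bigl(\log|s/\ell_0^k|-\log|s|_\lambda\bigr). \]
For $a\in A^+$, the function $u\circ a$ differs by a constant from $k^{-1}\log|a^*s/\ell_0^k|$, so it extends to the part of $\bY$ over $\Omega$. Theorem \ref{C} says that $u\leq C\dist(\pi(\cdot),\lambda)+h$. By \eqref{contract}, for each $R$ there is a constant $C_R$, depending on $s$, such that
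\begin{equation}\label{upper}
u\circ a\leq C_R\,\rho(a)\quad\text{on }\pi^{-1}(\Omega_R),\qquad\text{for all }a\in A^+.
\end{equation}

Let $J_s\subset J_0$ be the stabiliser of $s$. Write the elements of $\bP(\Q_p)$ as $\bar nm$, with $\bar n$ in the unipotent radical and $m\in P\cap\bP$. Call $\bP_1$ \emph{adapted} to $s$ if its elements satisfy $m\in J_s$ and $a\bar na^{-1}\in J_s$ for all $a\in A^+$. All small enough $\bP_1$ are adapted, since $A^+$ does not expand the negative root groups. For such a group put
\[ w_a(x):=\int_{\bP_1}u(a\gamma x)\,d\gamma. \]
This is a finite average, attached to a product of translates of $a^*s$. So $w_a\in\mathscr W(\bP_1)$. It also satisfies \eqref{upper}.

\begin{lemm}\label{twosided}
Let $\xi\in Y$ be divisorial over $\Omega$. There is a constant $C$ such that $|w_a(\xi)|\leq C\rho(a)$ for all $a\in A^+$ with $\sup_{Y_\lambda}w_a\geq0$.
\end{lemm}
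\begin{proof}
By Lemma \ref{open}, the $\bP_1$-orbits in the compact set $S$ are open. Let $\xi_1,\dots,\xi_r$ represent them. By Corollary \ref{S}, $w_a-h$ attains its maximum on $S$. As $h$ vanishes on $S$ and on $Y_\lambda$, we have $w_a(\xi_i)\geq0$ for some $i$.

Take $R\geq h(\xi)$ as in Proposition \ref{harnack} for all the pairs $(\xi_i,\xi)$, and put $\eta=C_R\,\rho(a)$. The proposition, applied to $w_a-\eta$, gives $-2\eta\leq w_a(\xi)-\eta\leq0$.
\end{proof}

\begin{prop}\label{zeta}
The fibre $Y_\lambda$ has a unique Shilov point $\zeta_Y$. It lies over the generic point of each $Y_J$, and is fixed by $P(\Q_p)$. Moreover:
\begin{enumerate}
\item every neighbourhood of $\zeta_Y$ in $Y$ contains a set $\{|u_{s_1}|<\delta,\dots,|u_{s_r}|<\delta\}$ with $\delta>0$;
\item the estimate of Lemma \ref{twosided} holds for all $a\in A^+$.
\end{enumerate}
\end{prop}
\begin{proof}
Since $t$ centralises $P\cap\bP$, the function $u\circ t^n$ is invariant under any adapted $\bP_1$, so it equals $w_{t^n}$. Since $t$ preserves $Y_\lambda$, its supremum there is $0$. Fix a divisorial $\xi$ over $\Omega$. Lemma \ref{twosided} shows that for every $s$,
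\begin{equation}\label{limit}
|s/\ell_0^k|(t^n\xi)\longrightarrow|s|_\lambda.
\end{equation}
Hence $|ss'|_\lambda=|s|_\lambda|s'|_\lambda$.

As $\omega$ is big, every rational function on $Y_J$ is a ratio of two forms of the same weight. So $s/s'\mapsto|s|_\lambda/|s'|_\lambda$ defines compatible absolute values on the function fields of the $Y_J$. This is a point $\zeta_Y\in Y$.

Any finite set of regular functions on an affine open subset of $Y_J$ can be written as $s_i/s_0$, with a form $s_0\neq0$ that vanishes outside that subset. Thus $x$ is close to $\zeta_Y$ as soon as finitely many suitable $u_s(x)$ are small, which is (1). By \eqref{limit}, $t^n\xi\to\zeta_Y$. By continuity, $\pi(\zeta_Y)=\lambda$ and all $u_s(\zeta_Y)$ vanish. So $\zeta_Y$ is a Shilov point, and it is the only one by (1). The group $P(\Q_p)$ preserves $Y_\lambda$ and the spaces $\cM_k$, and acts on $L_\lambda$ by scalars. It therefore fixes $\zeta_Y$.

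Finally, for $\bar nm\in\bP_1$ and $a\in A^+$ we have $u(a\bar nm\zeta_Y)=u(a\bar na^{-1}\zeta_Y)=u(\zeta_Y)=0$. So $w_a(\zeta_Y)=0$, which proves (2).
\end{proof}

\subsection{Orbits of arbitrary points}
\begin{prop}\label{main}
Let $0\neq s\in\cM_k$, and let $x_0\in Y$ lie over $\Omega$. There are an arbitrarily small compact open subgroup $J\subset H$, a $J$-stable neighbourhood $U'$ of $x_0$, and a constant $C$, such that for all $x\in U'$ and $a\in A^+$,
\[ \int_J\min\bigl(1,|u_s(ajx)|\bigr)\,dj\leq C\rho(a)(1+\log\|a\|). \]
\end{prop}
\begin{proof}
Choose a uniform pro-$p$ group $J\subset J_s$ such that $\bP_1=J\cap\bP(\Q_p)$ is adapted. By Lemma \ref{approx}, if $J$ is small, the image of $x_0$ in $Y_J^{\an}$ has a neighbourhood $V$ with a generator $e$ of $\omega$ such that $|\ell_0/e|=1$ on the preimage $U$ of $V$. We take $V$ to be connected and strictly affinoid, with \'etale coordinates as in the Appendix. Let $U'$ be the preimage of the set $V'$ of Lemma \ref{remez}. In what follows, constants $C$ are independent of $a$ and $x$.

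By \eqref{upper}, $u\circ a\leq\eta:=C\rho(a)$ on $U$. Choose an integer $n\geq0$ with $n\leq C+\log\|a\|$ such that $J':=J^{p^n}$ satisfies $aJ'a^{-1}\subset J$. Then $f=a^*s/e^k$ is an analytic function on the cover $V_{J'}$ of $V$ at level $J'$, and
\[ \varphi:=u\circ a-\eta=k^{-1}\log|f|+\text{constant}\leq0. \]
The $J$-average $\psi$ of $\varphi$ is a function on $V$. It is a positive multiple of $\log|\mathrm{Norm}(f)|$, plus a constant.

If $\xi\in U$ is divisorial, then $J\xi$ is a finite union of $\bP_1$-orbits by Lemma \ref{open}. So $\psi(\xi)+\eta$ is an average of the values of $w_a$ at finitely many fixed points. By Proposition \ref{zeta}(2), $\psi(\xi)\geq-C_\xi\,\rho(a)$. View $x\in U'$ as an $F$-point, for some $F$. Lemma \ref{remez} gives
\begin{equation}\label{atr}
\psi(x_r)\geq-C\rho(a)\log(1/r)\qquad(r\leq r_0),
\end{equation}
where $x_r$ is the Gauss point of the polydisc $B(x,r)$ around the image of $x$ in $V$.

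The group $J/J'$ has a normal series of length $n$ with elementary abelian quotients. By Lemma \ref{split}, over $B(x,r_0p^{-3n})$ the cover $V_{J'}$ is a disjoint union of copies of this polydisc, centred at the points $jx$ for $j\in J/J'$. Take $r=r_0p^{-3n-2k}$. On the concentric polydisc of radius $r$ in each copy, the Schwarz lemma gives $|f-f(jx)|\leq p^{-2k}\sup|f|$. Since $\varphi\leq0$, it follows that $\max(\varphi,-1)$ is constant on that smaller polydisc. Comparing centres with Gauss points, we obtain
\[ \int_J\min(1,-\varphi(jx))\,dj\leq-\psi(x_r). \]
The result follows from \eqref{atr} and $|u\circ a|\leq\eta-\varphi$.
\end{proof}

\begin{coro}\label{Q}
Let $Q\subset H$ be a compact subgroup with $\Lie Q+\Lie\bP=\fh$, and let $\cK\subset Y$ be a compact $Q$-stable set lying over $\Omega$. For each $s\neq0$, uniformly in $x\in\cK$,
\[ \int_Q\min\bigl(1,|u_s(t^nqx)|\bigr)\,dq=O\bigl(n\rho(t)^n\bigr). \]
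\end{coro}
\begin{proof}
Cover $\cK$ by finitely many of the sets $U'$, and let $J$ be the intersection of the corresponding groups. The estimate of the proposition holds for $J$ and all $x\in\cK$, with a larger constant. Put $Q'=Q\cap J$, and let $\bP_1\subset J$ be adapted. The set $\bP_1Q'$ is open in $J$, and Haar measure on it is proportional to the image of the product measure. As $u\circ t^n$ is $\bP_1$-invariant, the estimate holds for $Q'$. Finally, $Q$ is a finite union of cosets $Q'q$.
\end{proof}

\subsection{Conclusion}\label{concl}
We now let $K^\flat$ and $Y$ vary. The transition maps are surjective on the fibres over $\lambda$, so by uniqueness the points $\zeta_Y$ are compatible. In the limit they give a unique Shilov point $\zeta(\lambda,c)$ of $X_{\lambda,c}$, for each $c\in\Pi$.

The group $G(\Af)$ acts transitively on $\cB\times\Pi$ and preserves the notion of Shilov point. So $\zeta$ is defined on $\cB\times\Pi$ and is equivariant. It is continuous because the orbit maps $G(\Af)\to\cB\times\Pi$ are open. For the same reason $K$ has finitely many orbits on $\cB\times\Pi$, so the Shilov points have finite image in $X_K^{\an}$.

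\begin{proof}[Proof of Theorem \ref{B}]
For part (2), write $f=s/s'$. Then $\log|f|-\log|f(\zeta)|=k(u_s-u_{s'})$, and Corollary \ref{Q} applies.

For any $y\in\Fl^{\an}$, the function $g\mapsto\ell_0(gy)$ is a non-zero matrix coefficient of an irreducible algebraic representation. So its zero set in $H$ has measure zero. Let $g_0$ be such that $\pi(g_0x)\in\Omega$, and fix $s$. By Proposition \ref{main} at $g_0x$, the series $\sum_n\min(1,|u_s(t^njg_0x)|)$ is integrable over some open subgroup $J$. Hence $u_s(t^ngx)\to0$ for almost all $g\in H$. Since $\Cp$ is separable, $X$ is second countable. So by Proposition \ref{zeta}(1), countably many forms $s$ suffice to test convergence to $\zeta$. This proves part (1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
\emph{Part} (1). It remains to show that a point $x$ whose orbit has finite image in $X_K^{\an}$ lies in the image of $\zeta$. By Theorem \ref{B}(1), some sequence $t^ngx$ converges to $\zeta(\lambda,c(x))$. Its image in $X_K^{\an}$ is eventually constant. So $t^ngx\in K\zeta(\lambda,c(x))$ for large $n$, and equivariance gives the claim.

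\emph{Part} (3). It suffices to show that an $N(\Q_p)$-invariant probability measure $\nu$ on a compact $H$-stable set $\cK\subset Y$ is the Dirac measure at $\zeta_Y$.

Let $W\in\fn$ and $y\in\Fl^{\an}$. In projective coordinates, $\exp(\beta W)y$ is a polynomial in $\beta\in\Q_p$. As $|\beta|\to\infty$ it tends to the point given by the leading coefficient, which lies in the subvariety $\Fl^W$ where $W$ vanishes. By invariance and dominated convergence, $\pi_*\nu$ is supported on the analytification of $\Fl^W$. The intersection of these subvarieties is $\{\lambda\}$, because only the highest weight line is killed by $\fn_\lambda$. So $\nu$ is supported on $\cK\cap Y_\lambda$.

The measures $\nu_n=t^{-n}_*\nu$ are also $N(\Q_p)$-invariant and supported on $\cK\cap Y_\lambda$. Let $Q$ be a compact open subgroup of $N(\Q_p)$. By Corollary \ref{Q},
\[ \int\min(1,|u_s|)\,d\nu=\int\!\!\int_Q\min\bigl(1,|u_s(t^nqx)|\bigr)\,dq\,d\nu_n(x)\longrightarrow0. \]
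So every $u_s$ vanishes on the support of $\nu$, which is therefore $\{\zeta_Y\}$.

\emph{Part} (2). Write $g_n=\theta_na_n\theta_n'g_n^\flat$. We may pass to a subsequence with $\theta_n\to\theta$, and then $\Sigma_b=\theta\Sigma_\lambda$. Let $\sigma_n$ be the image of Haar measure on $K$ under $\gamma\mapsto\theta_n'g_n^\flat\gamma x$. We must show that the measures $a_{n*}\sigma_n$ concentrate near $\Sigma_\lambda$.

Since $G^\flat$ commutes with $H$ and $\Theta$ is compact, all the $\sigma_n$ are invariant under one compact open subgroup $J_1\subset H$. They are also supported in one compact set $\cK$. To see this, let $G'$ be the product of the $\Q$-isotropic simple factors of $G^{\rm ad}$. The map from $X$ to the corresponding space for $G'$ is proper, because anisotropic factors have projective Shimura varieties. The group $G'$ has no compact real factor, so $G'_{\Q_p}$ is a factor of $G_1$. Hence this proper map is $G^\flat$-invariant, and $G^\flat Kx$ is relatively compact.

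Suppose first that $G(\Q_p)x$ is relatively compact. Then the $a_{n*}\sigma_n$ are supported in one compact $G(\Q_p)$-stable set. They are invariant under $a_nJ_1a_n^{-1}$, which eventually contains any given element of $N(\Q_p)$. By part (3), all their weak limits are supported on $\Sigma_\lambda$.

Suppose next that $\rho(a_n)\log\|a_n\|\to0$. As $R\to\infty$, the upper semicontinuous functions $y\mapsto\vol\{j\in J_1:h(jy)\geq R\}$ on $\Fl^{\an}$ decrease to $0$. By Dini's theorem they do so uniformly. Thus for large $R$, the compact set $\cK\cap\pi^{-1}(\Omega_R)$ has $\sigma_n$-measure close to $1$, uniformly in $n$. Fix $K^\flat$, $Y$ and $s$. Cover the part of the image of this compact set that lies in $Y$ by finitely many sets $U'$ as in Proposition \ref{main}, with groups $J\subset J_1$. On each $U'$ the image of $\sigma_n$ is $J$-invariant, so the integral of $\min(1,|u_s\circ a_n|)$ over $U'$ tends to $0$. We conclude by Proposition \ref{zeta}(1).

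\emph{The non-proximal case.} Let $N_0$ be the unipotent radical of $P_0$. Its fixed variety $\Fl^{N_0}$ is non-empty and stable under the connected group $P_0$. If $P_0$ has no fixed point, it has positive dimension. In an irreducible representation, $A$ acts by scalars on the $N_0$-invariants. So each $z\in\Fl^{N_0}(\Cp)$ is fixed by the cocompact subgroup $(AN_0)(\Q_p)$ of $H$, and $G(\Q_p)z$ is compact.

These varieties and the action are defined over a finite extension $E$ of $\Q_p$. The variety $\Fl^{N_0}$ has algebraic points of arbitrarily large degree over $E$, and the degree is constant on orbits. So there are infinitely many disjoint compact orbits. Their preimages in $X$ are closed and $G(\Af)$-stable, and they are non-empty by Theorem \ref{C}. Their images in $X_K^{\an}$ are the required sets.
\end{proof}

\appendix
\section{Functions and coverings on small polydiscs}

\subsection{A lower bound}
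Let $V$ be a connected smooth strictly affinoid space of dimension $d$ over $\Cp$, with an \'etale map $T=(T_1,\dots,T_d)$ to the unit polydisc, in the sense of rigid geometry. The derivations $\partial/\partial T_i$ are bounded. So there is an $r_0\in p^{\Z}$, $r_0<1$, such that for all $F$ and $x\in V(F)$, Taylor's formula defines a section of $T$ through $x$ over the closed polydisc of centre $T(x)$ and radius $r_0$.

For $r\leq r_0$ in $p^{\Z}$, let $B(x,r)\subset V_F$ be the image of the polydisc of radius $r$, and $x_r$ its Gauss point. Thus $B(x,r)$ is the connected component of $x$ in $\{|T-T(x)|\leq r\}$.

\begin{lemm}\label{remez}
Let $x_0$ be an interior point of $V$. After decreasing $r_0$, there are a neighbourhood $V'$ of $x_0$, a finite set $\Xi\subset V$ of divisorial points, and a constant $C$, with the following property. Let $0\neq\Phi\in\mathscr O(V)$, and suppose that $\psi=\alpha\log|\Phi|+\beta\leq0$ on $V$, with $\alpha>0$. Then for all $F$, $x\in V'(F)$ and $r\leq r_0$,
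\[ \psi(x_r)\geq C\log(1/r)\,\min_\Xi\psi. \]
\end{lemm}
\begin{proof}
By Noether normalisation there is a finite surjective map $y$ from $V$ to the unit $d$-polydisc. It is flat, say of degree $D$. Since $x_0$ is interior, $y(x_0)$ reduces to a closed point \cite[Proposition 2.5.2]{Ber}. After a translation, $|y(x_0)|<r_*<1$ for some $r_*\in p^{\Q}$. Take $V'=\{|y|<r_*\}$ and $r_0\leq r_*$. Let $\Xi$ be the fibre over the Gauss point of the polydisc of radius $r_*$.

Let $\Psi=\alpha\log|\mathrm{Norm}_y\Phi|+D\beta$. This is the sum of $\psi$ over the fibres of $y$, with multiplicities. Its value at the Gauss point of centre $y(x)$ and radius $r'$ is a convex function of $\log r'$. This value is at most $0$ for $r'=1$, and at least $D\min_\Xi\psi$ for $r'=r_*$. So for $r'=r^D$ it is at least
\[ D^2\,\frac{\log r}{\log r_*}\,\min_\Xi\psi. \]
As $\psi\leq0$, the same lower bound holds for $\psi$ at each point above that Gauss point.

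Let $W$ be the connected component of $x$ in $\{|y-y(x)|\leq r^D\}\subset V_F$. It surjects onto the polydisc, so it contains such a point. Since $\psi$ attains its maximum on $B(x,r)$ at $x_r$, it remains to show that $W\subset B(x,r)$. Each $T_i$ satisfies a monic equation $\chi_i(y,T_i)=0$ of degree $D$, whose coefficients are power-bounded functions of $y$. On $W$ we have $|\chi_i(y(x),T_i)|\leq r^D$, so $T_i$ is within $r$ of a root of $\chi_i(y(x),\cdot)$. Closed discs of radius $r$ are equal or disjoint, and $W$ is connected. Hence $|T_i-T_i(x)|\leq r$ on $W$.
\end{proof}

\subsection{Splitting of coverings}
The following is well known.

\begin{lemm}\label{split}
Let $\Gamma$ be a finite $p$-group with a normal series of length $n$ whose quotients are elementary abelian. An \'etale $\Gamma$-torsor over a closed polydisc of radius $r\in p^{\Z}$ over $F$ is trivial over the concentric polydisc of radius $rp^{-3n}$.
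\end{lemm}
\begin{proof}
By induction we may assume that $n=1$, and then that $\Gamma=\mu_p$. Line bundles on a polydisc are trivial, so the torsor is obtained by extracting a $p$-th root of a unit $1+f$, with $f(0)=0$ and $|f|<1$. On the polydisc of radius $rp^{-3}$ we have $|f|\leq p^{-3}<p^{-p/(p-1)}$. So the binomial series for $(1+f)^{1/p}$ converges there.
\end{proof}

\begin{thebibliography}{HMR2}
\bibitem[Ber]{Ber} V. Berkovich, \emph{Spectral theory and analytic geometry over non-Archimedean fields}, Math. Surveys Monogr. 33, AMS, 1990.
\bibitem[BP]{BP} G. Boxer, V. Pilloni, \emph{Higher Coleman theory}, arXiv:2110.10251.
\bibitem[CL]{CL} A. Chambert-Loir, \emph{Mesures et \'equidistribution sur les espaces de Berkovich}, J. reine angew. Math. 595 (2006).
\bibitem[COU]{COU} L. Clozel, H. Oh, E. Ullmo, \emph{Hecke operators and equidistribution of Hecke points}, Invent. Math. 144 (2001).
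\bibitem[De]{De} P. Deligne, \emph{Vari\'et\'es de Shimura: interpr\'etation modulaire, et techniques de construction de mod\`eles canoniques}, Proc. Sympos. Pure Math. 33, Part 2, 1979.
\bibitem[DLLZ]{DLLZ} H. Diao, K.-W. Lan, R. Liu, X. Zhu, \emph{Logarithmic Riemann--Hilbert correspondences for rigid varieties}, J. Amer. Math. Soc. 36 (2023).
\bibitem[Dis]{Dis} D. Disegni, \emph{$p$-adic equidistribution of CM points}, arXiv:1904.07743.
\bibitem[Fa]{Fa} Y. Fang, \emph{Metrized ample line bundles in non-Archimedean geometry II}, arXiv:2511.21835.
\bibitem[Fu]{Fu} Y. Fu, \emph{Towards a $p$-adic nowhere density conjecture of Hecke orbits}, arXiv:2506.06932.
\bibitem[GK]{GK} E. Goren, P. Kassaei, \emph{$p$-adic dynamics of Hecke operators on modular curves}, J. Th\'eor. Nombres Bordeaux 33 (2021).
\bibitem[He]{He} T. He, \emph{Perfectoidness via Sen theory and applications to Shimura varieties}, arXiv:2407.14488.
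\bibitem[HMR1]{HMR1} S. Herrero, R. Menares, J. Rivera-Letelier, \emph{$p$-adic distribution of CM points and Hecke orbits I: Convergence towards the Gauss point}, Algebra Number Theory 14 (2020).
\bibitem[HMR2]{HMR2} S. Herrero, R. Menares, J. Rivera-Letelier, \emph{Statistical properties of Hecke correspondences}, arXiv:2607.21505.
\bibitem[vHX]{vHX} P. van Hoften, L. X. Xiao, \emph{Monodromy and irreducibility of Igusa varieties}, arXiv:2102.09870.
\bibitem[KS]{KS} A. Kret, S. W. Shin, \emph{$H^0$ of Igusa varieties via automorphic forms}, arXiv:2102.10690.
\bibitem[Lo]{Lo} D. Loeffler, \emph{Spherical varieties and norm relations in Iwasawa theory}, J. Th\'eor. Nombres Bordeaux 33 (2021).
\bibitem[MY]{MY} K. Madapusi, A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
\bibitem[Mu]{Mu} D. Mumford, \emph{Hirzebruch's proportionality theorem in the non-compact case}, Invent. Math. 42 (1977).
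\bibitem[RC1]{RC1} J. E. Rodr\'iguez Camargo, \emph{Geometric Sen theory over rigid analytic spaces}, arXiv:2205.02016.
\bibitem[RC2]{RC2} J. E. Rodr\'iguez Camargo, \emph{Locally analytic completed cohomology}, arXiv:2209.01057.
\bibitem[Sch]{Sch} P. Scholze, \emph{On torsion in the cohomology of locally symmetric varieties}, Ann. of Math. 182 (2015).
\bibitem[Th]{Th} A. Thuillier, \emph{Th\'eorie du potentiel sur les courbes en g\'eom\'etrie analytique non archim\'edienne}, thesis, Universit\'e de Rennes 1, 2005.
\bibitem[To]{To} D. Townsend, \emph{$p$-adic equidistribution of special loci in a product of modular curves}, arXiv:2608.23052.
\end{thebibliography}

\end{document}
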